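\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf A Bannai--Ito theorem for multivariate\\ $P$-polynomial association schemes}
\author{Claude}
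\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finiteness of distance-regular graphs of fixed valency is extended to any number of variables. We consider multivariate $P$-polynomial association schemes whose recurrence relations have a fixed full-dimensional shape, graded or attached to a root system, with non-zero extreme coefficients. For fixed valency, all but finitely many of them are shown to be orbit schemes of a Weyl group on a finite quotient of its weight lattice. In the primitive graded case, only the symmetrizations of polygons of prime length remain. The case of one variable is a new proof of the Bannai--Ito conjecture.
\end{abstract}

\section{Introduction}

Our aim is to carry the finiteness theorem for distance-regular graphs of fixed valency over to $P$-polynomial association schemes in several variables, and to identify the infinite families that survive.

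We first fix the terminology. A symmetric association scheme on a finite set $X$ is a family $\{A_\alpha\}_{\alpha\in\cD}$ of non-zero symmetric $0$--$1$ matrices indexed by $X$, which contains the identity, sums to the all-ones matrix and satisfies
\[
A_\alpha A_\beta=\sum_{\gamma\in\cD}p_{\alpha,\beta}^{\gamma}A_\gamma .
\]
We write $d(x,y)=\alpha$ if $(A_\alpha)_{xy}=1$. The valency $k_\alpha$ is the row sum of $A_\alpha$. The scheme is primitive if every $A_\alpha$ other than the identity defines a connected graph.

The $P$-polynomial schemes in one variable are the distance-regular graphs. Bannai and Ito \cite{BI} conjectured that, polygons apart, there are only finitely many of each valency. After a long series of partial results, surveyed in \cite{DKT}, this was proved by Bang, Dubickas, Koolen and Moulton \cite{BDKM}. Recent diameter bounds from local data can be found in \cite{Chen}.

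Bivariate $P$-polynomial schemes were introduced by Bernard, Cramp\'e, Poulain d'Andecy, Vinet and Zaimi \cite{BCPVZ}. The notion was extended to any number of variables in \cite{BKZZ} and translated into graph theory in \cite{BCVZZ}. Recurrences governed by root systems were proposed in \cite{IT} and \cite[Section 5]{BKZZ}. Later work has produced many examples and a theory of imprimitivity \cite{HK,Kur,Zhu}. To our knowledge, no analogue of the theorem of \cite{BDKM} was known in two or more variables.

We prove such an analogue in every number of variables (Theorem \ref{thm:main}). The role of the polygons is played by the orbit schemes of Weyl groups on finite tori. No $Q$-polynomial property and no group action is assumed, and for graded recurrences the Weyl group is part of the conclusion. We do assume that the extreme coefficients of the recurrences do not vanish in the interior of the domain. This is automatic in one variable, but is a restriction in general.

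Three ingredients come from the one-variable theory \cite{BI,BDKM}. The intersection numbers are piecewise constant, conjugate eigenvalues have equal multiplicities, and the conjugates of an algebraic integer cannot crowd into a short interval. We replace the last fact by a statement on analytic hypersurfaces, proved with an auxiliary polynomial in the spirit of Bombieri and Pila \cite{BP}. We also use Bilu's equidistribution theorem \cite{Bilu,BR} and plane wave expansions like those of Macdonald's spherical functions \cite{Mac}. Neither the theorem of \cite{BDKM} nor Ivanov's diameter bound is used.

Section \ref{sec:def} contains the definitions, the main theorem and some elementary lemmas. Examples are given in Section \ref{sec:ex}. In Section \ref{sec:weyl}, a Weyl group is extracted from any infinite family of bounded valency. The proof is completed in Section \ref{sec:fin}, and Section \ref{sec:out} lists some remaining questions.

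\section{$P$-polynomial association schemes of a given shape}\label{sec:def}

\subsection{Definitions and main result}

Let $e_1,\dots,e_\ell$ be the standard basis of $\ZZ^\ell$. We use multi-index notation, and $\alpha\le\beta$ denotes the coordinatewise order.

\begin{defi}
A \emph{shape} is a tuple $\cP=(P_1,\dots,P_\ell)$ of lattice polytopes $P_i=-P_i\subset\RR^\ell$ for which there is a linear form $\omega$ whose maximum on each $P_i$ is attained only at $e_i$. The shape is
\begin{itemize}
\item \emph{solid} if every $P_i$ has interior points;
\item \emph{graded} if $\delta_1+\dots+\delta_\ell\le1$ for all $\delta$ in all the $P_i$;
\item of \emph{root type} if $P_i=\conv(We_i)$, where $W$ is the Weyl group of a root system with weight lattice $\ZZ^\ell$ and fundamental weights $e_i$.
\end{itemize}
\end{defi}

We perturb $\omega$ so that it is injective on $\ZZ^\ell$. We write $\beta\preceq\alpha$ if $\alpha-\beta$ lies in the real cone spanned by the vectors $e_i-\delta$, $\delta\in P_i$. This order extends $\le$. For a shape of root type it is the dominance order.

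\begin{defi}\label{def:main}
Let $\cD$ be a downset of $(\NN^\ell,\preceq)$ containing the $e_i$. A symmetric association scheme $\{A_\alpha\}_{\alpha\in\cD}$, with $A_0$ the identity, is \emph{$P$-polynomial of shape $\cP$} if, for all $i$ and all $\alpha,\beta\in\cD$:
\begin{itemize}
\item[(i)] $p_{e_i,\alpha}^{\beta}\ne0$ implies $\beta-\alpha\in P_i$;
\item[(ii)] $p_{e_i,\alpha}^{\alpha+e_i}\ne0$ if $\alpha+e_i\in\cD$;
\item[(iii)] $p_{e_i,\alpha}^{\alpha+\delta}\ne0$ for every vertex $\delta$ of $P_i$, if all lattice points of $\alpha+P_i$ lie in $\cD$.
\end{itemize}
\end{defi}

Conditions (i) and (ii) make the scheme $\ell$-variate $P$-polynomial in the sense of \cite{BKZZ}. Condition (iii) is the non-degeneracy mentioned above. For $\ell=1$ and $P_1=[-1,1]$, the definition gives exactly the distance-regular graphs.

A primitive scheme has a solid shape. Indeed, if $P_i$ lies in a hyperplane, then so do all labels occurring in a component of the graph $A_{e_i}$, and some $e_j$ is missed.

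\begin{defi}
Let $W$ be a Weyl group containing $-1$, and let $\Lambda$ be a $W$-invariant sublattice of finite index in the weight lattice $\ZZ^\ell$. The associated \emph{Weyl torus} is the scheme on $\ZZ^\ell/\Lambda$ in which the relation of $(x,y)$ is the $W$-orbit of $y-x$.
\end{defi}

\begin{thm}\label{thm:main}
Let $\cP$ be a solid shape which is graded or of root type, and let $k\ge1$. Consider, up to isomorphism, the $P$-polynomial schemes of shape $\cP$ with $k_{e_i}\le k$ for all $i$. If $\cP$ is not of root type, there are only finitely many. If $\cP$ is of root type, all but finitely many are Weyl tori for its group $W$, with $k_{e_i}=|We_i|$.
\end{thm}

\begin{cor}\label{cor:prim}
Let $\cP$ be any graded shape. All but finitely many primitive $P$-polynomial schemes of shape $\cP$ with all $k_{e_i}\le k$ are $\ell$-fold symmetrizations of a polygon of prime length.
\end{cor}

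From now on $\cP$ is solid and $k_{e_i}\le k$. The letters $c,C$ denote positive constants, which may change from line to line. Put $N=\max_{\alpha\in\cD}|\alpha|$. Each $e_i$ is interior to the cone defining $\preceq$, so
\[
\{\alpha\in\NN^\ell:|\alpha|\le cN\}\subset\cD,\qquad |\cD|\asymp N^\ell .
\]

\subsection{Monotonicity of the intersection numbers}

Let $n_{i,\delta}(\alpha)=p^{\alpha}_{e_i,\alpha+\delta}$. For $d(x,y)=\alpha$, this is the number of $z$ with $d(y,z)=e_i$ and $d(x,z)=\alpha+\delta$. We call the array $(n_{i,\delta}(\alpha))_{i,\delta}$ the \emph{column} at $\alpha$. Only finitely many columns are possible.

\begin{lem}\label{lem:mono}
Along a chain of $(\cD,\le)$, the column changes at most $C$ times. If $\alpha\le\beta$ have the same column, then the column is constant on the box $[\alpha,\beta]$.
\end{lem}

\begin{proof}
Put $\vartheta(\alpha)=\sum_{i,\delta}n_{i,\delta}(\alpha)\,\omega(\delta)$. If $\alpha+e_j\in\cD$, use (ii) to choose $x',x,y$ with $d(x',x)=e_j$, $d(x,y)=\alpha$ and $d(x',y)=\alpha+e_j$. By (i), every $z$ satisfies
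\[
\omega\big(d(x',z)-d(x',y)\big)\le\omega\big(d(x,z)-d(x,y)\big).
\]
Summing over the neighbours of $y$ gives $\vartheta(\alpha+e_j)\le\vartheta(\alpha)$. As $\omega$ is injective, equality forces the two columns to agree. Both claims follow, since $\vartheta$ takes finitely many values.
\end{proof}

\subsection{Eigenvalues and multiplicities}

Let $T_i$ be the matrix of multiplication by $A_{e_i}$ in the basis $\varepsilon_\alpha=A_\alpha/\sqrt{k_\alpha}$. It is symmetric, with entries
\[
t_i(\alpha,\beta)=\sqrt{n_{i,\beta-\alpha}(\alpha)\,n_{i,\alpha-\beta}(\beta)} .
\]
These belong to a fixed number field $\FF$. Induction on $\omega(\alpha)$ gives $\varepsilon_\alpha=\phi_\alpha(A_{e_1},\dots,A_{e_\ell})$, where the polynomial $\phi_\alpha$ contains $x^\alpha$ and otherwise only monomials $x^\beta$ with $\beta\prec\alpha$. The monomials with exponent in $\cD$ thus give a basis of the Bose--Mesner algebra. Hence
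\begin{equation}\label{eq:rec}
x_i\,\phi_\alpha=\sum_\beta t_i(\alpha,\beta)\,\phi_\beta\qquad(\alpha+e_i\in\cD)
\end{equation}
is an identity of polynomials.

Let $\Theta\subset[-k,k]^\ell$ be the set of joint eigenvalues of the $A_{e_i}$. It has $|\cD|$ elements. For $\theta\in\Theta$, the vector $(\phi_\alpha(\theta))_\alpha$ is the corresponding eigenvector of the $T_i$, and the multiplicity $m(\theta)$ satisfies
\[
K(\theta):=\sum_{\alpha\in\cD}\phi_\alpha(\theta)^2=\frac{|X|}{m(\theta)} .
\]
The $\phi_\alpha$ are orthonormal for the probability measure $\mu$ giving mass $1/K(\theta)$ to $\theta$. Since the $A_{e_i}$ are integer matrices, the points of $\Theta$ have algebraic integer coordinates, $\Theta$ is Galois stable, and \emph{$K$ is constant on Galois orbits}.

\begin{lem}\label{lem:zeros}
A non-zero polynomial $G$ of degree $d$ vanishes at no more than $CdN^{\ell-1}$ points of $\Theta$.
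\end{lem}

\begin{proof}
Let $x^\beta$ be the $\omega$-largest monomial of $G$. If $\alpha+\beta\in\cD$, the $\omega$-largest term of $G(T)\varepsilon_\alpha$ is a non-zero multiple of $\varepsilon_{\alpha+\beta}$. So the nullity of $G(T)$ is at most the number of $\alpha\in\cD$ with $\alpha+\beta\notin\cD$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Bivariate schemes of type $(a,b)$}

Let $\preceq_{(a,b)}$ be the partial order of \cite{BCPVZ}. The recurrences of type $(a,b)$ correspond to the shapes with $\delta\preceq_{(a,b)}e_i$ for all $\delta\in P_i$. These shapes are graded and finite in number, so Corollary \ref{cor:prim} applies to all of them at once. For instance, the recurrences computed in \cite[Section 3.2]{BCPVZ} show that the symmetrizations of a primitive strongly regular graph have the shape $P_i=\conv(\pm e_i,\pm(e_1-e_2))$. It is solid but not of root type.

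\subsection{Symmetrization of a distance-regular graph}

Take the $\ell$-th Cartesian power of the vertex set of a distance-regular graph. Sort the $\ell$ distances between two tuples as $d_1\ge\dots\ge d_\ell$, and put $\alpha_j=d_j-d_{j+1}$ with $d_{\ell+1}=0$. The matrix $A_{e_i}$ moves exactly $i$ entries to a neighbour. This $\ell$-fold symmetrization is $P$-polynomial of root type $C_\ell$, a graded shape. For $\ell=2$ it has type $(1,1/2)$. For the $n$-gon it is the Weyl torus $(\ZZ/n\ZZ)^\ell$ for the group of signed permutations. The exceptions in Corollary \ref{cor:prim} therefore do occur.

\subsection{Affine buildings}

The polytopes $\conv(We_i)$ also govern the Hecke operators of a locally finite regular affine building \cite{Par}. If the building is thick, then $k_{e_i}>|We_i|$. For an irreducible building, Theorem \ref{thm:main} thus shows that only finitely many schemes of its shape are locally isomorphic to it. This is a higher rank analogue of the non-existence of Moore graphs and thick generalized polygons of large diameter.

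\section{The stable recurrence and its Weyl group}\label{sec:weyl}

Fix an infinite sequence of pairwise non-isomorphic schemes as in Theorem \ref{thm:main}. Then $N\to\infty$. We must show that $\cP$ is of root type and that a subsequence consists of Weyl tori. We pass to subsequences without comment, and all asymptotic notation refers to the sequence.

\subsection{Symbols}

We may assume that the column at each fixed $\alpha$ is eventually constant. This gives limit operators $T_i$ and polynomials $\phi_\alpha$ indexed by $\NN^\ell$. The latter are orthonormal for the weak limit $\mu_\infty$ of $\mu$. By Lemma \ref{lem:mono} and Dickson's lemma, there is $t_0$ such that the limit of $t_i(\alpha,\alpha+\delta)$ depends only on $i$, $\delta$ and the numbers $\min(\alpha_j,t_0)$. A label is \emph{deep} if all $\alpha_j\ge t_0$. We increase $t_0$ when convenient.

A column $R=(n_{i,\delta})$ is \emph{persistent} if it is constant on cubes whose size tends to infinity. Its \emph{symbol} is the map $\sigma^R:(\CC^*)^\ell\to\CC^\ell$ with components
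\[
\sigma_i^R(u)=\sum_\delta\sqrt{n_{i,\delta}\,n_{i,-\delta}}\;u^\delta .
\]
We have $\sigma^R(u^{-1})=\sigma^R(u)$, and by (iii) the Newton polytope of $\sigma^R_i$ is $P_i$.

The relation $k_\gamma n_{i,\delta}=k_{\gamma+\delta}n_{i,-\delta}$ shows that $k_\gamma$ is proportional to $e^{2\ip{\rho_R}{\gamma}}$ inside such a cube, for some $\rho_R\in\RR^\ell$. Therefore $\sigma^R(e^{\rho_R})=(k_{e_1},\dots,k_{e_\ell})$. For a fixed label $\alpha$, the action of $A_\alpha$ far inside the cube gives
\begin{equation}\label{eq:count}
\sqrt{k_\alpha}\;\phi_\alpha(\sigma^R(u))=\sum_\delta n^R_{\alpha,-\delta}\,e^{\ip{\rho_R}{\delta}}u^\delta ,
\end{equation}
where $n^R_{\alpha,\delta}$ is the number of $z$ with $d(y,z)=\alpha$ and $d(x,z)-d(x,y)=\delta$.

Let $\TT$ be the unit torus, let $\Sigma_R=\sigma^R(\TT)\subset\RR^\ell$, and let $\nu_R$ be the image of Haar measure. For the column at deep labels we simply write $\sigma,\rho,\Sigma,\nu$.

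The $\omega$-leading monomials of the $\sigma^R_i$ are independent, so $x=\sigma^R(u)$ makes $\CC(u)$ a finite extension of $\CC(x)$. The solutions $v$ of $\sigma^R(v)=x$ are called \emph{branches}. They are conjugate algebraic functions of $x$ and come in pairs $v^{\pm1}$. Fix a large ball $F\subset\ZZ^\ell$ centred at $0$, and call $\Phi_\alpha=(\phi_{\alpha+\gamma})_{\gamma\in F}$ the \emph{window} at $\alpha$.

\begin{lem}\label{lem:waves}
Consider a box on which the column is $R$. At distance at least $C$ from its boundary,
\[
\phi_\alpha=\sum_v a(v)\,v^\alpha ,
\]
where $v$ runs over the branches and $a$ is a non-zero rational function depending on the box. Each $a(v)v^\alpha$ is a linear combination of the entries of $\Phi_\alpha$ whose coefficients are fixed algebraic functions.
\end{lem}

\begin{proof}
Choose a basis of $\CC(u)$ over $\CC(x)$ consisting of monomials $u^\gamma$, $\gamma\in F_0$, with $0\in F_0$. Express each $u^{\gamma\pm e_j}$ in this basis. After clearing denominators, this is a relation $\sum_\beta G_\beta(T)\varepsilon_{\alpha+\beta}=0$, valid far inside the box. By \eqref{eq:rec}, it gives $\sum_\beta G_\beta(x)\phi_{\alpha+\beta}=0$. So $u^\alpha\mapsto\phi_\alpha$ is the restriction of a $\CC(x)$-linear form on $\CC(u)$. Such a form is $f\mapsto\operatorname{Tr}(af)$. For the last claim, take $F\supset F_0$ and invert the matrix $(v^\gamma)_{v,\gamma\in F_0}$.
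\end{proof}

\subsection{The Weyl group}

\begin{prop}\label{pr:weyl}
There is a root system with weight lattice $\ZZ^\ell$ and fundamental weights $e_i$ whose Weyl group $W$ contains $-1$ and satisfies
\[
\RR[\sigma_1,\dots,\sigma_\ell]=\RR[u_1^{\pm1},\dots,u_\ell^{\pm1}]^W .
\]
Moreover, $\operatorname{supp}\mu_\infty\subset\Sigma\cup\cH$ for some algebraic hypersurface $\cH$.
\end{prop}

\begin{proof}
\emph{Step 1: the branches over $\Sigma$ are unimodular.} Apply Lemma \ref{lem:waves} to the deep labels. Outside a hypersurface $\cH$ defined over $\overline{\mathbb Q}$, we get
\begin{equation}\label{eq:growth}
\|\Phi_\alpha(\theta)\|\asymp\max_v|v^\alpha|,
\end{equation}
locally uniformly in $\theta$. If $\theta\in\operatorname{supp}\mu_\infty\setminus\cH$, orthonormality forces $|v^\xi|\le1$ for every branch and every $\xi$ with positive coordinates. As $v^{-1}$ is also a branch, all branches lie in $\TT$. In particular $\theta\in\Sigma$.

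Conversely, for a real polynomial $f$ and $\alpha$ deep enough,
\[
\int f^2d\nu=\|f(T)\varepsilon_\alpha\|^2=\int f^2\phi_\alpha^2\,d\mu_\infty\le\max_{\operatorname{supp}\mu_\infty}f^2 .
\]
Hence $\Sigma\subset\operatorname{supp}\mu_\infty$, and all branches over $\Sigma\setminus\cH$ lie in $\TT$.

Also, \eqref{eq:rec} gives $|\phi_\alpha(\theta)|\le C(\theta)^{|\alpha|}$ with $C(\theta)$ locally bounded on $\CC^\ell$. By \eqref{eq:growth}, the coordinates of the branches and their inverses are bounded when $\theta$ is bounded.

\emph{Step 2: reflection at a wall.} Fix $i$ and write $u=(z,y)$ with $y=u_i$, and $\alpha=(\alpha',s)$ with $s=\alpha_i$. Let $u\in\TT$ have algebraically independent coordinates, and put $\theta=\sigma(u)$. We claim that another branch over $\theta$ has the same $z$.

Suppose not. The shifts $S_j$, $j\neq i$, commute with the $T$'s in the region where all coordinates of $\alpha'$ are large. Applying a suitable polynomial in these shifts to $(\phi_\alpha(\theta))$, we get a solution $\psi$ of $T_j\psi=\theta_j\psi$ ($1\le j\le\ell$) in this region, with $\psi_\alpha=u^\alpha$ for $s\ge t_0$.

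Each $\psi'=(S_j-z_j)\psi$ is a solution supported in the strip $s<t_0$. Such a solution vanishes for large $\alpha'$. Indeed, the polynomials $G$ of degree at most $d$ form a space of dimension $\asymp d^\ell$, while the vanishing of $G(T)\varepsilon_\alpha$ on the strip imposes $O(d^{\ell-1})$ linear conditions. So some $G\ne0$ with algebraic coefficients satisfies them. Then $G(\theta)\psi'_\alpha=0$ and $G(\theta)\neq0$.

Thus $\psi_\alpha=z^{\alpha'}\psi_0(s)$ for large $\alpha'$. The sequence $\psi_0$ satisfies $T_j(z)\psi_0=\theta_j\psi_0$, where $T_j(z)$ is a Hermitian band matrix indexed by $\NN$. Multiply by $\overline{\psi_0(s)}$, sum over $s\le L$ and take imaginary parts. For large $L$ this gives
\[
0=\operatorname{Im}\sum_{s\le L<s'}\overline{\psi_0(s)}\,T_j(z)_{ss'}\,\psi_0(s')=-\frac12\,\frac{\partial\sigma_j}{\partial\arg y}(u)
\]
for every $j$. This is absurd, since the Jacobian of $\sigma$ does not vanish at $u$.

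\emph{Step 3: the reflection is monomial.} Fix $z$ as above. By L\"uroth's theorem, the Laurent polynomials $\sigma_j(z,y)$ generate a field $\CC(g(y))$, and $\deg g\ge2$ by Step 2. Their poles lie in $\{0,\infty\}$, and $\sigma_i$ contains both $y$ and $y^{-1}$. If $g(0)\ne g(\infty)$, the field would be $\CC(y^d)$ with $d\ge 2$, which is impossible as $\sigma_i$ contains $y$. So we may take $g$ to be a Laurent polynomial. The field is stable under reflection in the unit circle, so we may also take $g$ real on the circle, say of trigonometric degree $d$.

By Step 1, almost every value of $g$ on the circle is taken there $2d$ times. So $g$ oscillates $2d$ times between its extreme values, and by Chebyshev's classical argument $g=A+B\cos(d\arg y-\varphi)$. Again $d=1$. Therefore
\[
\sigma(z,\kappa/y)=\sigma(z,y),\qquad|\kappa|=1 .
\]
Here $\kappa=\kappa(z)$ is the ratio of the coefficients of $y^{-1}$ and $y$ in $\sigma_i$. As $z$ is generic, this is an identity of rational functions. By the boundedness in Step 1, $\kappa$ has no zeros or poles on $(\CC^*)^{\ell-1}$, so it is a constant times a monomial. The constant is positive and unimodular, hence equal to $1$. We have found a reflection $s_i$ of $\ZZ^\ell$ which preserves $\sigma$ and fixes $e_j$ for $j\ne i$.

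\emph{Step 4: conclusion.} The group $W=\langle s_1,\dots,s_\ell\rangle$ preserves the $P_i$, so it is finite. For $\alpha\in\NN^\ell$, the monomial $u^\alpha$ is the $\omega$-leading one in the invariant $\sigma(u)^\alpha$. So $\alpha$ is $\omega$-largest in its orbit, and the cone $\RR_{\ge0}^\ell$ lies in a closed chamber of $W$. Its facets lie in mirrors, so it is that chamber.

We have $s_i\alpha=\alpha-\alpha_ir_i$ with $r_i=e_i-s_ie_i$. Thus the $r_i$ are simple roots, the coroots are the coordinates, and the $e_i$ are the fundamental weights. Comparing leading monomials shows that the $\sigma_i$ generate all invariants. Finally $-1\in W$, because $\sigma(u^{-1})=\sigma(u)$.
\end{proof}

We write $wu$ for the point with $(wu)^\alpha=u^{w\alpha}$. The branches of $\sigma$ are the $wu$, $w\in W$.

\begin{cor}\label{cor:type}
We have $P_i=\conv(We_i)$ for all $i$. If $\cP$ is graded, the root system is $C_\ell$ (with $C_1=A_1$).
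\end{cor}

\begin{proof}
The polytope $P_i$ is $W$-invariant, so it suffices to see that $e_i$ is its only dominant vertex. This is clear if $\cP$ is of root type.

Let $\cP$ be graded. A non-zero dominant lattice point of $P_i$ is some $e_j$ with $\omega(e_j)\le\omega(e_i)$. For the $\omega$-smallest $e_i$ we get $P_i=\conv(We_i)$, so solidity makes the root system irreducible. As $e_j-r_j\in P_j$, each simple root has a non-negative coordinate sum. Among irreducible systems with $-1\in W$, the Cartan matrices show that only $C_\ell$ has this property. In the usual numbering, $\omega(e_j)\le\omega(e_i)$ means $j\le i$, and then $e_j\in\conv(We_i)$.
\end{proof}

\subsection{Rigidity of the symbol}

\begin{lem}\label{lem:rigid}
If $R$ is persistent and $\Sigma_R\subset\Sigma$, then $\sigma^R=\sigma$.
\end{lem}

\begin{proof}
For a dominant weight $\gamma$, put $h_\gamma(b)=\max_w\ip{b}{w\gamma}$. For $v\in(\CC^*)^\ell$, choose $u$ with $\sigma(u)=\sigma^R(v)$ and put $g_\gamma(v)=h_\gamma(\log|u|)$.

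The $j$-th elementary symmetric function of the $u^{w\gamma}$ is a combination of monomials $x^\beta$ with $\beta\preceq j\gamma$. So it is a Laurent polynomial in $v$ with exponents in $j\conv(W\gamma)$. Hence $g_\gamma$ is plurisubharmonic and at most $h_\gamma(\log|v|)+C$. It vanishes on $\TT$ by hypothesis. Its maximum on the torus $\log|v|=b$ is convex in $b$, so the constant can be removed:
\begin{equation}\label{eq:BW}
g_\gamma(v)\le h_\gamma(\log|v|).
\end{equation}
Choose $w$ such that $h_\gamma(\rho_R)=\ip{\rho_R}{w\gamma}$ for all dominant $\gamma$. Since $\sigma^R(e^{\rho_R})=\sigma(e^\rho)$, inequality \eqref{eq:BW} gives $\ip{\rho_R}{w\gamma}\ge\ip{\rho}{\gamma}$.

Let $\kappa_i>0$ be the coefficient of $v^{we_i}$ in $\sigma_i^R$ divided by that of $u^{e_i}$ in $\sigma_i$. For deep $\alpha$, the coefficient of $v^{w\alpha}$ in $\phi_\alpha(\sigma^R(v))$ is a fixed positive multiple of $\kappa^\alpha$. By \eqref{eq:count}, it is also a positive integer multiple of
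\[
e^{\ip{\rho_R}{w\alpha}}/\sqrt{k_\alpha}\ \ge\ e^{\ip{\rho}{\alpha}}/\sqrt{k_\alpha}\ \ge\ c .
\]
Therefore $\kappa_i\ge1$ for all $i$.

Let $b$ be an integer vector interior to the chamber where $h_\gamma(b)=\ip{b}{w\gamma}$. Put $v=v_0z^b$, with $v_0\in\TT$ and $z\in\CC$. As $z\to\infty$, the implicit function theorem gives a solution $u$ with $u^{e_i}\sim\kappa_iv^{we_i}$. For regular dominant $\gamma$, the function $g_\gamma(v)-\log|v^{w\gamma}|$ is subharmonic and non-positive on $|z|>1$, and has limit $\log\kappa^\gamma\ge0$ at infinity. By the maximum principle it vanishes. So $u^\gamma=v^{w\gamma}$ for large $z$, that is, $u=wv$. Thus $\sigma^R(v)=\sigma(v)$ for all $z$ and all $v_0$.
\end{proof}

\section{Finiteness for fixed valency}\label{sec:fin}

We shall show that the symbol is $\sigma$ on almost all of $\cD$, since otherwise $K$ would separate conjugate eigenvalues. Heights will then force $\rho=0$.

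\subsection{Galois orbits near a hypersurface}

\begin{lem}\label{lem:galois}
Let $f$ be real analytic, with non-vanishing gradient, near a closed ball $B\subset\RR^\ell$. Let $\kappa:\Theta\to\RR$ be constant on Galois orbits. If $Y\subset\Theta\cap B$ and $\max_Y|f-\kappa|\to0$, then $|Y|=o(|\cD|)$.
\end{lem}

\begin{proof}
Cover $B$ by finitely many charts and rescale. We may then assume that $f=y_1$ in real analytic coordinates $y_1,\dots,y_\ell$, which extend holomorphically to the closed polydisc of radius $2$, and that $Y$ lies in the cube $|y_j|\le1$.

Fix a large integer $M$ and a level $\tau\in[-1,1]$. There are $2^{d^{\ell+1}}$ polynomials of degree less than $d$ in each $x_j$ with integer coefficients in $[0,2^d)$. They are bounded by $2^{Cd}$ on the polydisc and on $[-k,k]^\ell$, with $C$ independent of $M,\tau,d$.

Expand their restrictions to $y_1=\tau$ in powers of $y_2/2,\dots,y_\ell/2$. The Taylor coefficients are at most $2^{Cd}$, and $(Md)^{\ell-1}$ of them have all exponents less than $Md$. Prescribing these to within $2^{-Md}$ leaves $2^{O(d^\ell)}$ possibilities. For large $d$, two polynomials fall in the same class. Their difference $G\ne0$ satisfies $|G|\le2^{-Md/2}$ on the slice $y_1=\tau$ of the cube, and on a slab $|y_1-\tau|<\eta$ around it.

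If $G(\theta)\ne0$, the product of $G$ over the Galois orbit of $\theta$ is a non-zero integer. So the proportion of this orbit in the slab is $O(1/M)$. Finitely many slabs cover the cube, and eventually the points of $Y$ in any one orbit lie in a single slab. The zeros of the finitely many $G$ are negligible by Lemma \ref{lem:zeros}. Hence $\limsup|Y|/|\cD|=O(1/M)$, and $M$ is arbitrary.
\end{proof}

\subsection{The recurrence along a ray}

Let $b$ be a dominant linear form, possibly zero, with stabilizer $W_I=\langle s_i:i\in I\rangle$. Give $u^\delta$ the \emph{$b$-degree} $\ip{b}{\delta}$. The Laurent polynomial $\phi_\alpha(\sigma(u))$ has $b$-degree $\ip{b}{\alpha}$. Let $\psi_\alpha$ be its top homogeneous part, and $\sigma_i^b$ that of $\sigma_i$. The top part of \eqref{eq:rec} reads
\begin{equation}\label{eq:face}
\sigma_i^b\,\psi_\alpha=\sum_{\delta\in\conv(W_Ie_i)}t_i(\alpha,\alpha+\delta)\,\psi_{\alpha+\delta}.
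\end{equation}
For $b=0$ this is \eqref{eq:rec} itself.

\begin{lem}\label{lem:transfer}
If $F$ is large enough, then far inside $\cD$ the window of $\psi$ at $\alpha\pm e_j$ is obtained from the window at $\alpha$ by a matrix from a finite list. Its entries lie in $\FF[u^{\pm1}]$, and in $\FF[x]$ if $b=0$.
\end{lem}

\begin{proof}
We claim that for every direction $\eta\ne0$, one of the equations \eqref{eq:face} has a unique $\eta$-extreme term, with invertible coefficient.

For $i\notin I$, the equation relates $\psi_\alpha$ and $\psi_{\alpha+e_i}$ with invertible coefficients. This settles the claim unless $\ip{\eta}{e_i}=0$ for all $i\notin I$. In that case $\eta$ lies in the span of the coroots indexed by $I$. Write $\ip{\eta}{w\,\cdot\,}=\ip{\eta^+}{\cdot\,}$ with $w\in W_I$ and $\eta^+$ dominant for $W_I$, and choose $j\in I$ with $\ip{\eta^+}{r_j}>0$. Then $we_j$ is the only $\eta$-extreme point of $\conv(W_Ie_j)$, and $\ip{\eta}{we_j}>0$. Its coefficient is non-zero by (iii).

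By compactness, the extreme term exceeds the others by at least $c|\eta|$. So if $|\beta-\alpha|$ is larger than a constant, taking $\eta=\beta-\alpha$ expresses $\psi_\beta$ through values at points strictly closer to $\alpha$. Iterating proves the lemma.
\end{proof}

Fix $\xi\in\NN^\ell$ with positive coordinates. Consider the points $t\xi$, from a large constant $t$ until $t\xi$ nearly leaves $\cD$. By Lemma \ref{lem:mono}, this range consists of a bounded number of \emph{segments} $[s,s']$, with $s'-s\to\infty$ and a constant column on $[s\xi,s'\xi]$, together with boundedly many further points. We shorten the segments by a constant so that Lemma \ref{lem:waves} applies to all their windows. A segment is \emph{long} if $s'-s\ge cN$. The other segments have length $o(N)$.

Take a long segment $[s,s']$ with column $R$. A closed ball $B\subset\Sigma_R\setminus\cH$ is \emph{good} if:
\begin{itemize}
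\item the fixed algebraic functions introduced so far are analytic near $B$;
\item $\nu_R$ has a smooth positive density on $B$;
\item each coordinate of each branch of $\sigma^R$ has modulus either identically $1$ or nowhere $1$ on $B$.
\end{itemize}
The union of the good balls is dense in $\Sigma_R$, and we may shrink a good ball freely. Let $\ba(\theta)$ be the vector of the $a(v)v^{s\xi}$, for the branches $v$ that are unimodular on $B$. Let $Q$ be a cube of side $cN$ in $[s\xi,s'\xi]$, at distance at least $cN$ from the boundary, and put
\[
q(\theta)=K(\theta)^{-1}\sum_{\alpha\in Q}\phi_\alpha(\theta)^2\in[0,1].
\]

\begin{lem}\label{lem:local}
(a) For uniformly bounded functions $f$ on $[-k,k]^\ell$ with Lipschitz constants $o(N)$,
\[
\sum_{\theta\in\Theta}q(\theta)f(\theta)=|Q|\Big(\int f\,d\nu_R+o(1)\Big).
\]
(b) For $\theta\in\Theta\cap B$ with $q(\theta)\ge c$, we have $K(\theta)\asymp|\cD|\,\|\ba(\theta)\|^2$.
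\end{lem}

\begin{proof}
(a) The left side is $\sum_{\alpha\in Q}f(T)_{\alpha\alpha}$. For polynomials of degree at most $c'N$, with $c'$ small, it equals $|Q|\int f\,d\nu_R$. By Jackson's theorem, such polynomials approximate $f$ uniformly to within $o(1)$.

(b) Throughout the box, $|a(v)v^\alpha|\le C\|\Phi_\alpha\|\le C\sqrt K$. So the non-unimodular branches are at most $\sqrt K e^{-c'N}$ on $Q$. This gives $qK\le C|Q|(\|\ba\|^2+Ke^{-2c'N})$. In the other direction, $\|\Phi_\alpha\|\ge c\|\ba\|$ for each $\alpha\in Q$, so $K\ge c|Q|\,\|\ba\|^2$.
\end{proof}

Let $\cG$ be the multiplicative group generated by the functions $v^\xi$, where $v$ runs over the branches of all persistent columns. It is finitely generated, lies in a finite Galois extension of $\CC(x)$, and is stable under complex conjugation on $B$. Let $\cV$ be the real span of the functions $\log|g|$ on $B$, for $g\in\cG$.

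\begin{lem}\label{lem:const}
The map $g\mapsto dg/g$ is injective on $\cG\otimes\RR$, and $\cV$ contains no non-zero constant.
\end{lem}

\begin{proof}
The branches come in inverse pairs, so each element of $\cG$ has norm $1$ over $\CC(x)$. The constants in $\cG$ are therefore roots of unity. So $\cG$ modulo torsion embeds in the group of divisors of a normal projective model. Since the residues of $dg/g$ give the divisor of $g$, the first claim follows.

If $\sum_j\tau_j\log|g_j|$ is constant on $B$, then $\sum_j\tau_j\,d\log(g_j\bar g_j)=0$. The element $\sum_j(g_j\bar g_j)\otimes\tau_j$ is then zero in $\cG\otimes\RR$, and so is the constant.
\end{proof}

\subsection{The first long segment}

\begin{prop}\label{pr:first}
The first long segment has symbol $\sigma$. Moreover, $K(\theta)\le C|\cD|$ for at least $c|\cD|$ points $\theta\in\Theta$.
\end{prop}

\begin{proof}
Let $[s,s']$ be this segment and $R$ its column. Then $s=o(N)$. Take any good ball $B\subset\Sigma_R$. Transport the initial window to $s\xi$, using Lemma \ref{lem:waves} along the segments and Lemma \ref{lem:transfer} between them. This gives
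\[
\ba=\sum_{j}\mathbf c_j\,g_j ,
\]
with boundedly many terms. Here the $\mathbf c_j$ are fixed vectors of algebraic functions, and each $g_j\in\cG$ is a product of $O(s)$ generators.

Merge the terms whose quotient $g_j/g_{j'}$ is constant along the sequence, and discard those that vanish. Then all quotients $g_j/g_{j'}$ with $j\neq j'$ tend to infinity in $\cG$. At least one term remains, since $\ba\ne0$.

Each $\log|g_j/g_{j'}|$ is either bounded in $\cV$, or converges after normalization to a non-zero analytic function. Shrink $B$ so that these limits have no zeros, and so that the $\mathbf c_j$ are analytic and non-vanishing. Then one of the terms dominates: there is $f=\log|g_{j_0}|$ such that each $|g_j|e^{-f}$ either tends to $0$ uniformly or converges smoothly to a positive function.

For two terms of the second kind, Lemma \ref{lem:const} shows that the gradient of $\arg(g_j/g_{j'})$ is unbounded. Shrink $B$ so that its normalized limit does not vanish. Finally, if $\|f\|\to\infty$ in $\cV$, then $f/\|f\|$ tends to some $f_\infty$, which is non-constant by Lemma \ref{lem:const}. In this case, shrink $B$ so that the gradient of $f_\infty$ does not vanish.

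Let $\chi\ge0$ be a smooth non-zero function supported in $B$, and put $Z=\chi\,\|\ba\|^2e^{-2f}$. It is bounded, with Lipschitz constant $O(s)=o(N)$. In $\int Z\,d\nu_R$ the cross terms tend to zero, by integration by parts, so this integral is at least $c$. By Lemma \ref{lem:local}(a), at least $c|\cD|$ points of $\Theta\cap B$ have $q\ge c$ and $Z\ge c$. By Lemma \ref{lem:local}(b), these points satisfy
\[
\log\big(K(\theta)/|\cD|\big)=2f(\theta)+O(1).
\]
If $\|f\|\to\infty$, dividing by $2\|f\|$ contradicts Lemma \ref{lem:galois}. So $f$ is bounded, and $K\le C|\cD|$ at these points.

It follows that $\mu_\infty(B)>0$, so $B$ meets $\Sigma$ by Proposition \ref{pr:weyl}. The initial good ball was arbitrary, hence $\Sigma_R\subset\Sigma$. Lemma \ref{lem:rigid} concludes the proof.
\end{proof}

\subsection{The other long segments}

We now have to cross long segments, and we must exclude exponential cancellation in the gaps between them. Call a function of $u$ \emph{small} if it is a Laurent polynomial over $\FF$, of degree $o(N)$ and logarithmic height $o(N)$, divided by a fixed Laurent polynomial.

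\begin{lem}\label{lem:small}
Let $u(\theta)$ be an analytic branch of $\sigma$ on a closed ball $B$, and let $g\ne0$ be a small function whose denominator does not vanish there. Then $|g(u(\theta))|=e^{o(N)}$ for all but $o(|\cD|)$ points $\theta\in\Theta\cap B$.
\end{lem}

\begin{proof}
The upper bound is clear. The product of the $W$-translates of the numerator is $G(\sigma(u))$, with $G\ne0$ of degree $o(N)$. It suffices to bound $|G(\theta)|$ from below. By Lemma \ref{lem:zeros}, $G$ vanishes at $o(|\cD|)$ points of $\Theta$. The points $u(\theta)$ have bounded height, so the other values $G(\theta)$ are non-zero algebraic numbers of height $o(N)$. By the product formula, all but a proportion $o(1)$ of their conjugates over $\FF$ have modulus at least $e^{-o(N)}$.
\end{proof}

On a long segment with symbol $\sigma$, put $a_w(t)=a(wu)(wu)^{t\xi}$ for $w\in W$. Let $[s_1,s_1']$ and $[s_2,s_2']$ be consecutive long segments, both with symbol $\sigma$. Since $s_2-s_1'=o(N)$, Lemmas \ref{lem:waves} and \ref{lem:transfer} give
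\begin{equation}\label{eq:J}
a_w(s_2)=\sum_{w'\in W}J_{ww'}\,a_{w'}(s_1'),
\end{equation}
where the entries of $J$ are small.

\begin{lem}\label{lem:minor}
For every $I$, the submatrix $J_I=(J_{ww'})_{w,w'\in W_I}$ has non-zero determinant.
\end{lem}

\begin{proof}
Fix a dominant $b$ with stabilizer $W_I$, and put $L=\ip{b}{\xi}$. On each of the two segments, with $S$ the shift $t\mapsto t+1$,
\begin{equation}\label{eq:proj}
a_w(t)=\prod_{w'\ne w}\frac{S-(w'u)^\xi}{(wu)^\xi-(w'u)^\xi}\;\phi_{t\xi}.
\end{equation}
For $w\in W_I$, this shows that $a_w(t)$ has $b$-degree at most $tL$. Its component $a^0_w(t)$ of degree $tL$ is a fixed linear combination of the $\psi_{t'\xi}$ with $0\le t'-t<|W|$.

For $w\notin W_I$, the degree of $a_w(t)$ is at most $tL+C$ at the start $s_j$ of the segment, and it grows at the rate $\ip{b}{w\xi}<L$. So it is at most $tL+C-c(t-s_j)$. Moving the starting points forward by a constant only multiplies $J$ by an invertible diagonal matrix. After doing so, we have on each segment
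\begin{equation}\label{eq:psi}
\psi_{t\xi+\gamma}=\sum_{w\in W_I}a_w^0(t)\,(wu)^\gamma\qquad(\gamma\in F).
\end{equation}

Suppose that $rJ_I=0$ for a row vector $r\ne0$. We may take its entries to be minors of $J_I$, or $0$ and $1$, and hence small. By \eqref{eq:J}, the sum $\sum_{w\in W_I}r_wa_w(s_2)$ has $b$-degree at most $s_2L-cN$. Taking the top part of $r$ gives a non-trivial linear relation, with small coefficients, among the $a_w^0(s_2)$.

By \eqref{eq:psi} and Lemma \ref{lem:transfer}, applied backwards to \eqref{eq:face}, the vector $a^0(s_1')$ is a small matrix times $a^0(s_2)$. So it lies in the span of $|W_I|-1$ small vectors. There is therefore a relation
\[
\sum_{w\in W_I}r'_w\,a^0_w(s_1')=0
\]
with small coefficients, where $r'_{w_0}\ne0$ for some $w_0$.

Choose a linear form $b'$ whose maximum on $W\xi$ is attained only at $w_0\xi$, and put $L'=\ip{b'}{w_0\xi}$. The polynomial $\psi_{t\xi}$ has $b'$-degree exactly $tL'$. At $t=s_1$, every $a_w^0(t)$ has $b'$-degree at most $s_1L'+C$. Hence, for $w\ne w_0$, the $b'$-degree of $a_w^0(s_1')$ is at most $s_1'L'-cN$. By \eqref{eq:psi}, that of $a_{w_0}^0(s_1')$ is $s_1'L'$. Non-zero small functions have degree $o(N)$ in absolute value, so the term $w_0$ in the last relation cannot cancel. This is a contradiction.
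\end{proof}

\begin{prop}\label{pr:all}
Every long segment has symbol $\sigma$.
\end{prop}

\begin{proof}
Suppose not, and let $[s,s']$ be the first long segment whose column $R$ has $\sigma^R\ne\sigma$. By Proposition \ref{pr:first}, it is preceded by long segments $[s_j,s_j']$, $1\le j\le m$, with $m\ge1$. In particular $s\ge cN$.

By Lemma \ref{lem:rigid}, there is a good ball $B\subset\Sigma_R$ disjoint from $\Sigma$. After shrinking it, we can choose a branch $u(\theta)$ of $\sigma$ such that $\log|u(\theta)|$ is dominant, with a constant stabilizer $W_I$. The function $f=\log|u^\xi|\in\cV$ is positive, hence non-constant by Lemma \ref{lem:const}. We may assume that its gradient and all fixed denominators do not vanish on $B$.

Since $s_1=o(N)$, the $a_w(s_1)$ are small and non-zero. Apply Lemma \ref{lem:small} to them and to the determinants of Lemma \ref{lem:minor}, and discard the $o(|\cD|)$ exceptional points. Along a long segment, each step multiplies $|a_w|$ by $e^f$ if $w\in W_I$, and by at most $e^{f-c}$ otherwise. Across a gap, the entries of $J$ and of $J_I^{-1}$ are at most $e^{o(N)}$. By induction on $j$,
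\[
\max_{w\in W_I}|a_w(s_j')|=e^{s_j'f+o(N)},\qquad\max_{w\notin W_I}|a_w(s_j')|\le e^{s_j'f-cN}.
\]
Lemma \ref{lem:transfer} applies in both directions across the last gap, so $\|\Phi_{s\xi}(\theta)\|=e^{sf(\theta)+o(N)}$.

By Lemma \ref{lem:local}(a), at least $c|\cD|$ points of $\Theta\cap B$ have $q\ge c$. At these points, Lemma \ref{lem:local}(b) gives $\|\Phi_{s\xi}\|^2\le K\le C|\cD|\,\|\Phi_{s\xi}\|^2$. So $\log K/(2s)=f+o(1)$ at a positive proportion of $\Theta$, contradicting Lemma \ref{lem:galois}.
\end{proof}

\subsection{Heights}

We write $\hgt$ for the absolute logarithmic Weil height. We use the equidistribution theorem of \cite{Bilu}, in its form over a number field \cite{BR}: if $z_1,z_2,\dots$ are distinct algebraic numbers with $\hgt(z_n)\to0$, then the uniform measure on the conjugates of $z_n$ over $\FF$ tends weakly to Haar measure on the unit circle.

\begin{prop}\label{pr:height}
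We have $\nu\le C\mu_\infty$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:mono} to the lines parallel to $(1,\dots,1)$. It shows that all but $O(N^{\ell-1})$ labels are centres of cubes, of any fixed size, with a constant column. It also shows that a column which occupies a positive proportion of $\cD$ occupies a cube of side $cN$. Such a cube meets some fixed ray in a long segment, so its symbol is $\sigma$ by Proposition \ref{pr:all}. Hence, for a fixed polynomial $G$, all but $o(|\cD|)$ rows of $G(T)$ consist of the coefficients of $G(\sigma(u))$.

Fix a weight $\gamma\ne0$ and an integer $t\ge1$. Let $G(\sigma(u))$ be a coefficient of $\prod_{w\in W}(z-u^{tw\gamma})$. Then $G\in\FF[x]$. Almost all rows of $G(T)$ are integer vectors of $\ell^1$-norm at most $2^{|W|}$. The other rows have boundedly many non-zero entries, taken from a finite set. Bound the Mahler measure of the characteristic polynomial of $G(T)$ row by row, using Hadamard's inequality at the infinite places and the ultrametric inequality at the finite ones. We obtain
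\[
\sum_{\theta\in\Theta}\hgt(G(\theta))\le|\cD|\big(\log(1+2^{|W|})+o(1)\big).
\]
Choose $u(\theta)$ above each $\theta$. The height of a root of a monic polynomial is at most $\log 2$ plus the sum of the heights of its coefficients. So the mean of $\hgt(u(\theta)^{\gamma})$ over $\Theta$ is at most $C/t+o(1)$, with $C$ independent of $t$. This mean therefore tends to $0$.

By Lemma \ref{lem:zeros}, $u(\theta)^\gamma$ takes any given value only $o(|\cD|)$ times. Its conjugates are bounded. By equidistribution, for all but $o(|\cD|)$ points $\theta$, the average of $u(\theta)^\gamma$ over its conjugates over $\FF$ is $o(1)$.

Now consider $O=\{\theta\in\Theta:K(\theta)\le C|\cD|\}$. It is Galois stable, and $|O|\ge c|\cD|$ by Proposition \ref{pr:first}. So the average over $O$ of $\sum_wu(\theta)^{w\gamma}$ tends to $0$ for each $\gamma\neq0$. Together with $1$, these orbit sums span the polynomials in $x$. Hence the uniform probability measure on $O$ tends to $\nu$. This measure is at most $C\mu$, and the claim follows.
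\end{proof}

\subsection{End of the proof}

\begin{lem}\label{lem:flat}
For deep $\alpha$, we have $\phi_\alpha(\sigma(u))=\sum_wa(wu)(wu)^\alpha$ with $a$ a Laurent polynomial. Moreover, $\rho=0$.
\end{lem}

\begin{proof}
By Proposition \ref{pr:height}, the $\phi_\alpha(\sigma(u))$ are bounded in $L^2(\TT)$. Take $\alpha=t\xi$ and let $t\to\infty$. On compact sets avoiding the poles, the cross terms vanish by the Riemann--Lebesgue lemma. Hence $a\in L^2(\TT)$.

By \eqref{eq:proj}, the denominator of $a$ is a product of factors $u^\gamma-\zeta$, with $\gamma$ primitive and $|\zeta|=1$. Each factor vanishes on a real hypersurface of $\TT$, and a pole there is not square integrable. So $a$ is a Laurent polynomial.

For large $t$, the $|W|$ terms of $\phi_{t\xi}(\sigma(u))$ have disjoint supports. By \eqref{eq:count}, the coefficients of $a$ are then non-negative. At $u=e^\rho$ we get, for all deep $\alpha$,
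\[
\sum_wa(we^\rho)\,e^{\ip{\rho}{w\alpha}}=\sqrt{k_\alpha}=Ce^{\ip{\rho}{\alpha}},
\]
with every $a(we^\rho)>0$. So $\rho$ is $W$-invariant, and $\rho=0$ because $-1\in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The shape is of root type by Corollary \ref{cor:type}. It remains to identify the schemes.

\emph{Local structure.} Choose base points arbitrarily, and let $(X_\infty,y_0)$ be a limit of the pointed schemes. A \emph{horofunction} $\zeta:X_\infty\to\ZZ^\ell$ is a pointwise limit of $z\mapsto d(x,z)-d(x,y_0)$, as all coordinates of $d(x,y_0)$ tend to infinity. It is surjective. Since $\rho=0$, its increments at any point sum to zero, so it is harmonic on the graph $\sum_iA_{e_i}$.

Let $\mathcal S_\alpha$ be the support of $\phi_\alpha(\sigma(u))$. By \eqref{eq:count}, if $d(y,z)=\alpha$, then $\zeta(z)-\zeta(y)\in\mathcal S_\alpha$. Each element of $\mathcal S_\alpha$ is obtained in this way for some $\zeta$, because $x$ can be chosen with prescribed labels to $y$ and $z$.

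By Lemma \ref{lem:flat}, $\zeta(z)-\zeta(y)$ lies within a bounded distance of $W\alpha$ when $\alpha$ is deep. The same holds for all $\alpha$, as one sees by moving $z$ a bounded distance to make the label deep. So for two horofunctions we have $\zeta'=\Psi\circ\zeta+O(1)$, where $\Psi(p)-\Psi(p')$ is within a bounded distance of $W(p-p')$.

A self-map of a Euclidean space which preserves distances up to a bounded error is at bounded distance from an affine isometry \cite{HU,BS}. Here the linear part preserves every $W$-orbit, so it is some $w\in W$. Then $\zeta'-w\zeta$ is bounded, harmonic and integer valued, hence constant.

It follows that $\mathcal S_\alpha$ is the single orbit $W\alpha$. So $\zeta$ is a bijection, and $d(y,z)$ is the dominant element in the orbit of $\zeta(z)-\zeta(y)$. In particular,
\[
\sigma_i=\sum_{\delta\in We_i}u^\delta,\qquad k_{e_i}=|We_i|,\qquad k_\alpha=|W|\ \text{ for deep }\alpha .
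\]

\emph{Global structure.} The base points were arbitrary. So eventually every ball of a given large radius in $X$ is isomorphic, with its labels, to a ball of $\ZZ^\ell$. Two such charts differ on a large overlap by an element of $\ZZ^\ell\rtimes W$. The cycles of the lattice graph are generated by cycles of bounded length. Continuing the charts therefore gives a covering of coloured graphs $\ZZ^\ell\to X$, with deck group $\Gamma\subset\ZZ^\ell\rtimes W$.

Far inside $\cD$, condition (iii) and the equality $k_{e_i}=|We_i|$ force each step in $We_i$ to occur exactly once. So $k_\alpha=|W|$ there, and $|X|\ge(|W|-o(1))|\cD|$.

On the other hand, the eigenspace of $\theta=\sigma(u)$ lifts to $\ZZ^\ell$. If $u$ has trivial stabilizer in $W$, the lift lies in the span of the $|W|$ plane waves $p\mapsto(wu)^p$. The remaining $\theta$ number $o(|\cD|)$ by Lemma \ref{lem:zeros}, and have bounded multiplicity by Lemma \ref{lem:transfer} applied on the lattice. Since $\sum_\theta m(\theta)=|X|$, for all but $o(|\cD|)$ eigenvalues the $|W|$ plane waves are distinct and all $\Gamma$-invariant.

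This forces $\Gamma$ to be a lattice $\Lambda$ of translations. It also shows that a proportion $1-o(1)$ of the character group $\Lambda^\perp$ of $\ZZ^\ell/\Lambda$ lies in the subgroup $\bigcap_ww\Lambda^\perp$. So this subgroup is all of $\Lambda^\perp$, and $\Lambda$ is $W$-invariant. The Bose--Mesner algebra is generated by the orbit sums $\sigma_i$. It is thus the image of the ring of invariants, which is the Bose--Mesner algebra of the Weyl torus $\ZZ^\ell/\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prim}]
The shape of a primitive scheme is solid. By Theorem \ref{thm:main} and Corollary \ref{cor:type}, all but finitely many of the schemes are Weyl tori of type $C_\ell$. Primitivity makes $\ZZ^\ell/\Lambda$ a simple $W$-module, so it is killed by a prime $p$. For large $|X|$ this prime is odd. The signed permutations then act irreducibly on $(\ZZ/p\ZZ)^\ell$, so $\Lambda=p\ZZ^\ell$.
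\end{proof}

\section{Outlook}\label{sec:out}

The main question left open is whether condition (iii) of Definition \ref{def:main} can be removed. Proposition \ref{pr:weyl} does not need it, so the stable recurrence is Weyl invariant for any sequence of bounded valency and bounded steps whose domains exhaust $\NN^\ell$. Without (iii), however, the recurrence could change its shape further out in the domain, and we have no substitute for Lemma \ref{lem:transfer}.

We have only treated symmetric schemes, which is why $-1\in W$. Commutative non-symmetric schemes should bring in the root systems $A_\ell$, $D_{2m+1}$ and $E_6$.

Our proof uses compactness and gives no explicit bound on the exceptions. Such bounds would be of interest, as would an extension to all commutative schemes with a connected relation of bounded valency. The latter problem is close to the combinatorial form of Sims' conjecture discussed at the end of \cite{BDKM}.

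\end{document}
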